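# Non-equilibrium steady states for strongly pinned oscillator lattices and rotor chains of arbitrary length

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the $\phi^4$ chain, coupled at its ends to Langevin baths at arbitrary temperatures, has a unique steady state, whatever its length. The same holds for strongly pinned polynomial lattices in any dimension, for polynomial chains with uniformly convex interactions, and for the standard rotor chain. Convergence holds at rate $\exp(-ct^\kappa)$ with an explicit $\kappa$. For harmonic interactions and for rotors this exponent is optimal, and for rotors it is the one conjectured by Cuneo and Eckmann.

## 1. Introduction

### 1.1 The models

Take a finite connected graph with $n$ sites and a nonempty set $B$ of bath sites. The *depth* of a site is its distance to $B$. Let $D$ be the largest depth, and assume $D\ge1$. With the convention $W_{ji}(s)=W_{ij}(-s)$, set
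$$H(q,p)=\sum_i\Big(\tfrac12p_i^2+U_i(q_i)\Big)+\sum_{\text{bonds }ij}W_{ij}(q_i-q_j).$$
We study the diffusion $X_t=(q_t,p_t)$ with transition kernel $P_t$ and generator
$$L=\sum_i\big(p_i\partial_{q_i}-\partial_{q_i}H\,\partial_{p_i}\big)+\sum_{b\in B}\big(\gamma_bT_b\,\partial_{p_b}^2+(\tau_b-\gamma_bp_b)\,\partial_{p_b}\big).$$
The frictions $\gamma_b>0$, temperatures $T_b>0$ and boundary forces $\tau_b\in\mathbb R$ are arbitrary. In the models below $H$ has compact sublevel sets and $LH\le C$, so there is no explosion.

A *chain* is the path $\{1,\dots,n\}$ with $B=\{1,n\}$. It has $D=\lceil n/2\rceil-1$.

**Model I (pinned lattices).** Here $q_i\in\mathbb R$. Each $U_i$ is a polynomial with leading term $\alpha_iq^{2k}$, where $\alpha_i>0$ and $k\ge2$. The interactions are $W_{ij}(s)=c_{ij}s^2$ with $c_{ij}>0$. We require every site $i\notin B$ to have a *parent*: a neighbour $j$ of smaller depth such that $i$ is the only neighbour of $j$ deeper than $j$. This holds for chains, and for boxes of any dimension with baths on a union of faces.

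**Model II (anharmonic interactions).** The graph is a chain and the $U_i$ are as in Model I. The interactions are polynomials of a common degree $2m$, with $2\le m<k$ and $W_{i,i+1}''>0$ everywhere.

**Model III (rotors).** The graph is a chain and $q_i\in\mathbb R/2\pi\mathbb Z$. The potentials are real analytic and the interactions are nonconstant. We put $1/k=0$ and assume:

**(ND)** Let $\Lambda$ be an interval of sites with depths in $[1,D-1]$. The isolated Hamiltonian chain on $\Lambda$, taken either with or without its pinning potentials, has no solution along which some $W_{i,i+1}''(q_i-q_{i+1})$ vanishes identically.

This condition is empty for $n\le6$. It holds for every $n$ if each interaction satisfies $|W'(s)|>\sum_{1<j<n}\|U_j'\|_\infty$ at the zeros of $W''$. Indeed, along such a solution the bond angle is constant, so the total momentum on one side of the bond grows linearly, contradicting conservation of energy. In particular, (ND) holds for the standard rotor chain $W_{i,i+1}=-c_i\cos$, unpinned or weakly pinned.

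### 1.2 Previous results

Convergence to a steady state follows from minorization on compact sets together with a Lyapunov function. Elesaely, Herzog and Liss [1] prove minorization, uniformly in small friction, in great generality. Their convergence theorem assumes the Lyapunov function, and their oscillator example has interactions at least as strong as the pinning. In that regime, existence and exponential convergence are known from work of Eckmann, Pillet, Rey-Bellet, Hairer, Thomas, Carmona and Cuneo [2–6].

When the pinning dominates, energetic sites oscillate rapidly and decouple from their neighbours. The best previous results for unequal temperatures are the following.

- Hairer and Mattingly [7] prove existence for **three** oscillators with harmonic interactions and pinning $|q|^{2k}$, $k>3/2$. They single out quartic pinning in longer chains as open. They also predict, formally, the dissipation law $\dot H\approx-cH^{1-2D(1-1/k)}$.
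- Cuneo, Eckmann and Poquet [8] treat **three** rotors, and Cuneo and Eckmann [9] treat **four**, with rate $\exp(-c\sqrt t)$. The exponent $1/(2\lceil n/2\rceil-2)$ is conjectured for length $n$ in [9, Remark 5.3]. A matching lower bound is proved in [10] for two rotors and one bath.

Long chains with damping but no noise are studied in [11, 12], and weakly anharmonic chains in [13]. To my knowledge, existence was open for all longer strongly pinned chains and rotor chains.

### 1.3 New results

Define
$$\kappa=\frac1{2D(1-1/k)}\in(0,1].$$

**Theorem 1.** *Consider Model I, II or III, and let $0<\theta<1/\max_bT_b$.*

*(a) There is a unique invariant probability measure $\pi$. It has a smooth density, and $\int e^{\theta H}d\pi<\infty$.*

*(b) There are $c,C>0$ such that, for all $t\ge0$,*
$$\Delta(t):=\sup_Xe^{-\theta H(X)}\|P_t(X,\cdot)-\pi\|_{TV}\le Ce^{-ct^\kappa}.$$

*(c) In Models I and III the exponent is optimal: for every $\kappa'>\kappa$, we have $\Delta(t)\ge e^{-t^{\kappa'}}$ for all large $t$.*

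Combining (a) with [6] removes the growth condition altogether. *A chain with confining polynomial pinning of any common degree, and polynomial interactions of any common degree with $W''>0$, has a unique steady state.*

The main step is a Lyapunov function with the dissipation rate predicted in [7].

**Theorem 2.** *Under the same assumptions, for every sufficiently small $\delta>0$ there is a smooth $V\ge1$ such that, outside a compact set,*
$$e^{\theta H}\le V\le e^{\theta H+H^{1-\delta}},\qquad LV\le-cH^{1-1/\kappa}\,V.$$

We claim no uniformity in $n$ or in the frictions. Part (c) concerns the weighted supremum, not each fixed initial point.

### 1.4 Method

At high energy the system is close to an integrable one whose Hamiltonian $h$ is convex in the actions. Resonances prevent the individual actions from being adiabatic invariants. However, the *tangent plane* $J$ of $h$ at an exactly resonant frequency is a local adiabatic invariant. This use of convexity comes from Nekhoroshev theory [14, 15].

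We show that the baths decrease a corrected version of $J$, so that its exponential is a local supersolution. We then add these exponentials, after raising each tangent plane slightly. Every point lies in a chart whose raised plane is above $h$. By convexity, each raised plane is below $h$ near the edge of its own chart. All cutoff errors are therefore exponentially small, and transitions between resonances never need to be analysed. Cut-off exponentials of averaged energies were used for short chains in [8, 9].

## 2. Charts at high energy

Constants may depend on the model, on $\theta$ and on $\delta$, but never on the chart. The energy scale $E$ is always sufficiently large.

### 2.1 Scaling

Put $q=E^{1/2k}x$, $p=E^{1/2}\xi$ and $\varepsilon=E^{-(1-1/k)/2}$. Let $\mu=E^{-1/2k}$ for oscillators and $\mu=E^{-1/2}$ for rotors. Then
$$E^{-1/2}\le\varepsilon\le\mu,\qquad \varepsilon^{4D}=E^{-1/\kappa}.$$
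The scaled Hamiltonian is
$$\mathsf H=H/E=\sum_i\big(\tfrac12\xi_i^2+\mathsf U_i(x_i)\big)+\varepsilon^2\sum_{ij}\mathsf W_{ij}(x_i-x_j),$$
where $\mathsf U_i(x)=E^{-1}U_i(E^{1/2k}x)$ and $\mathsf W_{ij}(s)=E^{-1/k}W_{ij}(E^{1/2k}s)$. In Models I and III, $\mathsf W=W$.

With $\{f,f'\}=\partial_xf\cdot\partial_\xi f'-\partial_\xi f\cdot\partial_xf'$, we have
$$L=\varepsilon^{-1}\{\cdot,\mathsf H\}+\mathcal B,\qquad \mathcal B=\sum_b\Big(\frac{\gamma_bT_b}{E}\partial_{\xi_b}^2+\big(\tau_bE^{-1/2}-\gamma_b\xi_b\big)\partial_{\xi_b}\Big).$$
Writing $\Gamma(G)=\sum_b\gamma_bT_b(\partial_{\xi_b}G)^2$, we get
$$Le^{\theta EG}=\theta E\,\big(LG+\theta\Gamma(G)\big)\,e^{\theta EG}.\tag{1}$$

Let $h=\sum h_i$, where $h_i=\xi_i^2/2+\alpha_ix_i^{2k}$ for oscillators and $h_i=\xi_i^2/2$ for rotors. On bounded sets, $\mathsf H-h$ and each of its derivatives are at most $C\mu$.

Let $(\phi_i,I_i)$ be angle-action variables for $h_i$, with frequency $\nu_i=dh_i/dI_i$. For rotors, $\phi_i=x_i$ and $\nu_i=I_i=\xi_i$. For oscillators, homogeneity gives
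$$h_i\propto I_i^{\frac{2k}{k+1}},\qquad \nu_i\propto I_i^{\frac{k-1}{k+1}},\qquad x_i=I_i^{\frac1{k+1}}x_i^\circ(\phi_i),\qquad \xi_i=I_i^{\frac k{k+1}}\xi_i^\circ(\phi_i),\tag{2}$$
with smooth nonconstant periodic functions $x_i^\circ,\xi_i^\circ$. In all models, $h$ is uniformly convex in $I$ on bounded sets.

### 2.2 Charts

Fix $A=20n$ for rotors and $A=20n+2k$ for oscillators. Given $g>0$, write
$$K=E^\delta,\qquad\eta=g^A,\qquad r=\eta^2.$$
A *chart* is a triple $(E,g,\omega)$ with the following properties:

- $g\le1/K$ and $\mu\le r^{10}$;
- $\omega=\nu(I^\omega)$ for an action vector with $\frac12\le h(I^\omega)\le4$;
- for every $\ell\in\mathbb Z^n$ with $|\ell|\le K$,
$$\ell\cdot\omega=0\quad\text{or}\quad|\ell\cdot\omega|\ge g.\tag{3}$$

Site $i$ is *slow* if $\omega_i=0$, and *fast* otherwise. A fast site has $|\omega_i|\ge g$.

At fast sites we use coordinates $(\phi_i,y_i)$, where $I_i=I_i^\omega+ry_i$. At slow sites we use $(\hat x_i,\hat\xi_i)$, where $x_i=r^{1/k}\hat x_i$ and $\xi_i=r\hat\xi_i$. For $\rho\le3$, let $\Omega_\rho$ be the set where all non-angular coordinates have modulus less than $\rho$. A fast oscillator has $I_i^\omega\ge cg^3$, so $r/I_i^\omega\le\eta$. The coordinates are therefore well defined, and $H\asymp E$ on $\Omega_3$.

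Define
$$J=h(I^\omega)+\omega\cdot(I-I^\omega).$$
On $\{h\le8\}$, convexity gives
$$0\le h-J\le C|\nu-\omega|,\qquad h-J\ge c_1r^2\ \text{ outside }\Omega_{1/2}.\tag{4}$$
For the last bound, a fast site contributes at least $c(I_i-I_i^\omega)^2$ to $h-J$, and a slow site contributes $h_i$.

### 2.3 Estimates in a chart

We write $f=O(\beta)$ if $f$ **and each of its derivatives in the chart coordinates** are bounded by a constant times $\beta$. The constant may depend on the order of the derivative. For circle-valued functions only derivatives are meant.

By (2), $x_i,\xi_i,J=O(1)$, and hence $\mathsf H-h=O(\mu)$. The Poisson tensor is constant in the chart coordinates, and
$$\{O(\beta),O(\beta')\}=O(r^{-3/2}\beta\beta').\tag{5}$$
Let $\partial_\omega=\omega\cdot\partial_\phi=\{\cdot,J\}$. Then
$$\{\cdot,h\}=\partial_\omega+Y,$$
where $Y$ has coefficients $O(\eta)$ that do not depend on the fast angles. Indeed, these coefficients are $\nu_i-\omega_i$ at fast sites and $O(r^{1-1/k})$ at slow sites.

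Expand $f=\sum_\ell f_\ell e^{i\ell\cdot\phi}$ in the fast angles, and set
$$\bar f=\sum_{\ell\cdot\omega=0}f_\ell e^{i\ell\cdot\phi},\qquad\tilde f=f-\bar f,\qquad\mathcal Rf=\sum_{|\ell|\le K,\ \ell\cdot\omega\ne0}\frac{f_\ell\, e^{i\ell\cdot\phi}}{i\,\ell\cdot\omega}.$$
Thus $\bar f$ is the average of $f$ along the flow of $\partial_\omega$. We call $f$ *invariant* if $f=\bar f$.

Fix a large integer $N$. We write $f\equiv f'$, and call the difference *negligible*, if it is $O(E^{-N+C_0})$ with $C_0$ depending only on the model. Every explicit error size used in Sections 4–6 exceeds a fixed power of $1/E$. We choose $N$ so large that these errors absorb negligible terms.

If $f=O(\beta)$ with $\beta\le1$, then (3) and the rapid decay of Fourier coefficients give
$$\bar f=O(\beta),\qquad\mathcal Rf=O(\beta/g),\qquad\partial_\omega\mathcal Rf=\mathcal R\partial_\omega f=\tilde f+O(\beta E^{-N}).$$

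**Lemma 3.** *Let $Q$ be a differential operator of order at most two with invariant coefficients of size $O(\eta)$. There is a linear operator $\mathcal S$, vanishing on invariant functions, such that for $f=O(\beta)$ with $\beta\le1$,*
$$\mathcal Sf=\mathcal Rf+O(\beta\eta/g^2),\qquad(\partial_\omega+Q)\mathcal Sf\equiv\tilde f\equiv\mathcal S(\partial_\omega+Q)f.$$

*Proof.* Take $\mathcal S=\sum_{j=0}^{j_0}(-\mathcal RQ)^j\mathcal R$. Since $Q$ commutes with averaging, both products telescope. Each factor $\mathcal RQ$ gains $\eta/g\le E^{-\delta}$, so a fixed $j_0$ suffices. ∎

## 3. Normal form

**Lemma 4.** *There is a symplectic embedding $\Phi=\mathrm{id}+O(r^8)$ of $\Omega_2$ into $\Omega_3$, with image containing $\Omega_1$, such that $\mathsf H\circ\Phi\equiv h+Z$, where $Z=\bar Z=O(\mu)$.*

*Proof.* Suppose the Hamiltonian has been brought to the form $h+Z+P$, with $Z=\bar Z=O(\mu)$ and $P=O(\mu g^j)$. This holds initially with $j=0$.

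Put $\chi=\mathcal RP=O(\mu g^{j-1})$. By (5), its Hamiltonian vector field is $O(r^8)$, so its time-one flow is $\mathrm{id}+O(r^8)$ on a slightly smaller domain. Moreover,
$$\{h,\chi\}=-(\partial_\omega+Y)\chi=-\tilde P+O(\mu g^{j+1}),\qquad\{O(\mu),\chi\}=O(\mu g^{j+1}).$$
By Taylor's formula, this flow transforms the Hamiltonian into $h+(Z+\bar P)+O(\mu g^{j+1})$. Stop after $\lceil N/\delta\rceil$ steps. ∎

In Sections 4–6 we pull $L$, $\mathcal B$ and $\Gamma$ back by $\Phi$ and keep their names. Write
$$\mathsf q_i=x_i\circ\Phi=x_i+O(r^8),\qquad\mathsf p_i=\xi_i\circ\Phi=\xi_i+O(r^8).$$
Because $\Phi$ is symplectic, $\partial_{\xi_b}$ becomes $\{\mathsf q_b,\cdot\}$. Up to negligible coefficients, the Hamiltonian vector field becomes
$$\mathcal A=\{\cdot,h+Z\}=\partial_\omega+Q,$$
with $Q$ as in Lemma 3. We have $\mathcal AJ=-\partial_\omega(h+Z)=0$, and
$$\mathcal A\mathsf q_i\equiv\mathsf p_i,\qquad\mathcal A\mathsf p_i\equiv F_i:=-\mathsf U_i'(\mathsf q_i)-\varepsilon^2\sum_{j\sim i}\mathsf W_{ij}'(\mathsf q_i-\mathsf q_j).\tag{6}$$
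For a slow rotor, $\tilde{\mathsf q}_i$ means the oscillating part of the small real function $\mathsf q_i-x_i$, and $\bar{\mathsf q}_i=\mathsf q_i-\tilde{\mathsf q}_i$.

## 4. The oscillation that reaches the baths

For slow neighbours $i,j$, put
$$\lambda_{ij}=\int_0^1\mathsf W_{ij}''\big(\bar{\mathsf q}_i-\bar{\mathsf q}_j+t(\tilde{\mathsf q}_i-\tilde{\mathsf q}_j)\big)\,dt.$$

**Lemma 5.** *Let $\Sigma$ be a set of slow sites. For $i\in\Sigma$, define*
$$f_i=\varepsilon^2\sum_{\substack{j\sim i,\ j\notin\Sigma\\ j\text{ slow}}}\lambda_{ij}\tilde{\mathsf q}_j-\varepsilon^2\sum_{\substack{j\sim i\\ j\text{ fast}}}\mathsf W_{ij}'(\mathsf q_i-\mathsf q_j).$$
*If all $f_i=O(\beta)$, then $\tilde{\mathsf q}_i\equiv\mathcal R^2f_i+O(\beta\eta/g^3)$ for all $i\in\Sigma$.*

*Proof.* By (6) and Lemma 3, $\tilde{\mathsf q}_i\equiv\mathcal S\tilde{\mathsf p}_i\equiv\mathcal S^2F_i$. At a slow site,
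$$\mathsf U_i''(\bar{\mathsf q}_i+t\tilde{\mathsf q}_i)=O(r^{2-2/k}+\mu)=O(r).$$
Also $\varepsilon^2\lambda_{ij}=O(r)$. Taylor's formula therefore gives
$$F_i=(\text{invariant})+f_i+\sum_{j\in\Sigma}O(r)\,\tilde{\mathsf q}_j.$$
So the vector $\tilde{\mathsf q}=(\tilde{\mathsf q}_i)_{i\in\Sigma}$ satisfies $\tilde{\mathsf q}\equiv\mathcal S^2f+\mathcal T\tilde{\mathsf q}$, where the linear operator $\mathcal T$ gains a factor $r/g^2\le\eta$. Iterate until the last term is negligible, and use $\mathcal S^2f_i=\mathcal R^2f_i+O(\beta\eta/g^3)$. ∎

Let $d\le D$ be the smallest depth of a fast site, and put
$$a=(\varepsilon/g)^{2d},\qquad v_b=\partial_\omega\mathsf q_b=\{\mathsf q_b,J\}\quad(b\in B).$$
If $d\ge1$, choose a fast site $i_d$ of depth $d$ and successive parents $i_{d-1},\dots,i_0\in B$. Define
$$w=\prod_{j=0}^{d-2}W''_{i_ji_{j+1}}(x_{i_j}-x_{i_{j+1}}),$$
with $w=1$ if $d=1$. This function involves only slow sites.

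**Lemma 6.** *(i) If $d=0$, then $\mathsf p_b=v_b+O(\eta)$ for all $b\in B$, and $\overline{v_b^2}\ge cg^4$ for some $b\in B$.*

*(ii) If $d\ge1$, then in Models I and III we have, for all $b\in B$,*
$$\tilde{\mathsf q}_b=O(a),\qquad v_b=O(a),\qquad\tilde{\mathsf p}_b=v_b+O(\eta a).$$
*Moreover, $\overline{v_{i_0}^2}\ge\varepsilon^{4d}(cw^2-Cg)$.*

*Proof.* (i) The first claim follows from (6). If $b$ is fast, then $v_b=\xi_b+O(\eta)$, and $\overline{\xi_b^2}\ge ch_b\ge cg^4$.

(ii) Let $\Sigma_l$ be the set of sites of depth at most $d-l$. Let
$$f=-W'_{i_{d-1}i_d}(x_{i_{d-1}}-x_{i_d}),$$
and let $w_l$ be the product of the factors of $w$ with $j\ge d-l$. We claim that, for $1\le l\le d$,
$$\tilde{\mathsf q}_i=O\big((\varepsilon/g)^{2l}\big)\ \ (i\in\Sigma_l),\qquad\tilde{\mathsf q}_{i_{d-l}}=\varepsilon^{2l}w_l\,\mathcal R^{2l}f+O\big((\varepsilon/g)^{2l}\eta/g\big).\tag{7}$$

For $l=1$, apply Lemma 5 to $\Sigma_1$ with $\beta=\varepsilon^2$. The only neighbour of $i_{d-1}$ outside $\Sigma_1$ is $i_d$, so $f_{i_{d-1}}=\varepsilon^2(f+O(\eta))$.

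Given (7) for $l$, apply Lemma 5 to $\Sigma_{l+1}$ with $\beta=\varepsilon^2(\varepsilon/g)^{2l}$. For $i=i_{d-l-1}$ and $j=i_{d-l}$, the parent property gives
$$f_i=\varepsilon^2\lambda_{ij}\tilde{\mathsf q}_j,\qquad\lambda_{ij}=W_{ij}''(x_i-x_j)+O(\eta).$$
Functions of the slow coordinates commute with $\mathcal R$, so (7) holds for $l+1$.

The upper bounds now follow from (7) with $l=d$ and from $\tilde{\mathsf p}_b\equiv\mathcal A\tilde{\mathsf q}_b$. We also obtain
$$\overline{v_{i_0}^2}=\varepsilon^{4d}\Big(w^2\,\overline{(\mathcal R^{2d-1}f)^2}+O(\eta g^{-4d})\Big),\qquad \eta g^{-4d}\le g.$$
The only fast angle on which $f$ depends is $\phi_{i_d}$. For rotors, some fixed nonzero Fourier mode of $f$ has modulus at least $c$. For oscillators, (2) gives such a mode of modulus at least $c\,\omega_{i_d}^{1/(k-1)}$. Since $\omega$ is bounded, both moduli are at least $c|\omega_{i_d}|$. Parseval's identity yields $\overline{(\mathcal R^{2d-1}f)^2}\ge c|\omega_{i_d}|^{4-4d}\ge c$. ∎

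## 5. Local supersolutions

The goal of this section and the next is the following statement, in the original variables.

**Proposition 7.** *For each chart there is a smooth function $\Psi$ on $\Omega_1$ such that*
$$|\Psi-\theta EJ|\le CEr^4,\qquad|\partial_{p_b}\Psi|\le E\ \ (b\in B),\qquad Le^\Psi\le-cE^{1-1/\kappa}e^\Psi.$$

### 5.1 Averaging the baths

**Lemma 8.** *In either case of Lemma 6, and for any fixed $\theta\ge0$, there is a function $G=J+O(r^8)$ such that $\{\mathsf q_b,G\}=O(a)$ and*
$$LG+\theta\Gamma(G)=-\sum_b\gamma_b(1-\theta T_b)\,\overline{v_b^2}+O(\eta a^2).\tag{8}$$

*Proof.* Since $\mathcal AJ=0$, we have $LJ+\theta\Gamma(J)\equiv F$, where
$$F=\sum_b\Big(\frac{\gamma_bT_b}E\{\mathsf q_b,v_b\}+\frac{\tau_b}{\sqrt E}v_b-\gamma_b\mathsf p_bv_b+\theta\gamma_bT_bv_b^2\Big)=O(a).$$

We first show that $\bar F$ has the form of the right side of (8). For $d=0$, this follows from Lemma 6(i) and (5). For $d\ge1$, we have $\bar v_b=0$. Products and brackets of $v_b$ with invariant functions therefore have mean zero, and
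$$\overline{\{\mathsf q_b,v_b\}}=\overline{\{\tilde{\mathsf q}_b,v_b\}}=O(r^{-3/2}a^2),\qquad\overline{\mathsf p_bv_b}=\overline{\tilde{\mathsf p}_bv_b}=\overline{v_b^2}+O(\eta a^2).$$
This proves the claim, since $E^{-1}r^{-3/2}\le\eta$.

It remains to remove $\tilde F$. If $d=0$, put $\mathcal B_0=0$. If $d\ge1$, obtain $\mathcal B_0$ from $\mathcal B$ by replacing $\mathsf q_b,\mathsf p_b$ by $\bar{\mathsf q}_b,\bar{\mathsf p}_b$. In both cases $\varepsilon\mathcal B_0$ has invariant coefficients of size $O(\eta)$, and $\mathcal B-\mathcal B_0$ has coefficients $O(ar^{-3})$.

Let $\mathcal S'$ be given by Lemma 3 for $Q+\varepsilon\mathcal B_0$, and set
$$G=J+G_1,\qquad G_1=-\varepsilon\mathcal S'F=O(\varepsilon a/g).$$
Since $\varepsilon\le r^{10}$,
$$LG_1\equiv-\tilde F+(\mathcal B-\mathcal B_0)G_1=-\tilde F+O(\eta a^2).$$
Finally, $\{\mathsf q_b,G_1\}=O(\eta a)$, so $\Gamma(G)=\Gamma(J)+O(\eta a^2)$. ∎

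Put $\Psi_0=\theta E\,G\circ\Phi^{-1}$. It satisfies the first two bounds of Proposition 7. Since $\theta T_b<1$ for all $b$, (1) and Lemmas 6 and 8 give
$$e^{-\Psi_0}Le^{\Psi_0}\le\begin{cases}-cEg^4,&d=0,\\-E\varepsilon^{4d}(c_2w^2-Cg),&d\ge1.\end{cases}\tag{9}$$
Here we used $w\circ\Phi^{-1}=w+O(r^8)$.

This proves Proposition 7 when $d=0$, because $g^4\ge\varepsilon^{4D}$. It also proves it when $w$ is a nonzero constant, which covers all of Model I, and Model III with $d=1$.

### 5.2 Rotors with $d\ge2$

By reflection we may assume $i_j=j+1$. Then $w(q)=\prod_{i=1}^{d-1}W''_{i,i+1}(q_i-q_{i+1})$. This function has zeros, so we average it over time.

**Lemma 9.** *There are $c,R>0$ such that $\int_0^1(P_tw^2)(q,p)\,dt\ge c$ whenever $|p_{d+1}-p_d|\ge R$.*

*Proof.* Suppose not. Then there is a sequence of initial data along which $|p_{d+1}-p_d|\to\infty$ and the integral tends to zero. Pass to a subsequence along which $q$ converges and all $p_i$ and $p_{i+1}-p_i$ converge in $[-\infty,\infty]$. Drive all the solutions by the same Brownian motions, and fix a Brownian path.

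Call the bond $(1,2)$ *broken* if $|p_1|+|p_2|\to\infty$. For $2\le i\le d$, call $(i,i+1)$ broken if $|p_{i+1}-p_i|\to\infty$.

All potential forces are bounded. Hence, up to functions that are uniformly Lipschitz on $[0,1]$, the angle $q_1(t)$ equals $p_1(1-e^{-\gamma_1t})/\gamma_1$, and $q_i(t)$ equals $tp_i$ for $1<i<n$. The angle of a broken bond is thus $\psi(t)$ plus a uniformly Lipschitz function, where $\psi'$ is monotone and $|\psi'|\to\infty$ in measure.

By van der Corput's first-derivative test, this angle becomes equidistributed on every time interval. In particular, the time integral of the force across a broken bond tends to zero, uniformly on $[0,1]$. The same is true of the pinning force at an interior site with $|p_i|\to\infty$.

The bond $(d,d+1)$ is broken, and the broken bonds cut $\{1,\dots,d\}$ into blocks. Consider a block with at least two sites. By Gronwall's lemma, its bond angles converge uniformly to those of one of the following systems.

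- If the block contains site 1, its initial momenta are bounded, and the limit is the chain on this block with its single bath. By Hörmander's condition (Section 8.1), its law has a density at each $t>0$. So almost surely each $W''$ is nonzero for almost every $t$.
- Otherwise the limit is the isolated Hamiltonian block. It is pinned if its momenta stay bounded. It is unpinned, after a common Galilean shift, if they diverge. The solution is analytic in time, so by (ND) each $W''$ vanishes only finitely often in $[0,1]$.

Thus, almost surely, every bond appearing in $w$, broken or not, satisfies
$$\lim_{s\downarrow0}\ \limsup\ \big|\{t\le1:|W''_{i,i+1}(q_i(t)-q_{i+1}(t))|\le s\}\big|=0,$$
where the limsup is along the sequence. Hence $\liminf\int_0^1w(q(t))^2dt>0$ almost surely. Fatou's lemma gives a contradiction. ∎

Define $u=-\int_0^1(1-t)P_tw^2\,dt$. The noise is additive and the drift has bounded derivatives of all positive orders. So $u$ is smooth and bounded, with bounded gradient. Integration by parts in $t$ gives
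$$Lu=w^2-\int_0^1P_tw^2\,dt.$$

Take $\Psi=\Psi_0+\beta u$, where $\beta=c_2E\varepsilon^{4d}=o(1)$. On $\Omega_1$ we have
$$|p_{d+1}-p_d|\ge\tfrac12\sqrt E\,g\ge R,\qquad|\partial_{p_b}\Psi_0|\le C\sqrt E\,a=o(1).$$
Therefore (9) and Lemma 9 give
$$e^{-\Psi}Le^\Psi=e^{-\Psi_0}Le^{\Psi_0}+\beta Lu+o(\beta)\le-c\beta.$$
This proves Proposition 7 for Model III.

## 6. Anharmonic interactions

We now prove Proposition 7 for Model II when both bath sites are slow. The factors $\lambda_{ij}$ are no longer bounded, so we repeat Lemmas 6 and 8 with weights. Here $k\ge3$, and so
$$\varepsilon\le\mu^2,\qquad E^{-1}\le\mu^6,\qquad\varepsilon^2\mu^{2-2m}\le\mu^2.$$

**Weights.** Suppose that sites $1,\dots,d_1$ are slow and site $d_1+1$ is fast. For $i<d_1$ and $l\ge0$, define the invariant functions
$$s_{i,l}=\mu^{-1}(\eta^{-1/2}\mathcal A)^l(\bar{\mathsf q}_i-\bar{\mathsf q}_{i+1})=O(\mu^{-1}\eta^{l/2}).$$
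They are negligible for $l$ larger than some fixed $l_0$.

Consider the monomials $M$ in the $s_{i,l}$, $l\le l_0$, that have degree at most $2m-2$ in the variables of each bond $i$. Let $\mathfrak m_1=\max_M|M|\ge1$. Write $O_1(\beta)$ for a sum of terms $M\cdot O(\beta)$, plus a negligible term. This class obeys three rules.

1. Averaging and $\partial_\omega$ commute with multiplication by $M$. So does $\mathcal R$, up to a negligible term: apply $\mathcal R$ to $\partial_\omega(M\mathcal Rf)\equiv M\tilde f$.
2. The operator $Q$ gains a factor $\eta^{1/2}$, because $Qs_{i,l}=\eta^{1/2}s_{i,l+1}$.
3. A coordinate derivative loses at most a factor $\mu^{-1}$.

By the first two rules, the estimates of Lemma 3 for $\mathcal A$, and Lemma 5, hold in this class with $\eta^{1/2}$ in place of $\eta$.

**Transmission.** Lemma 5 with $\Sigma=\{1,\dots,d_1\}$ gives $\tilde{\mathsf q}_i=O(\mu^2/g^2)=O(\mu\eta)$ on $\Sigma$. Since $\mathsf W''(s)=W''(s/\mu)$, it follows that
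$$\lambda_{i,i+1}=W''_{i,i+1}(s_{i,0})+\sum_{j<2m-2}s_{i,0}^j\,O(\eta).$$
Run the induction (7) on the sets $\{1,\dots,i\}$, with $i$ decreasing. Each step introduces the variables of one new bond, with degree at most $2m-2$. We obtain
$$\tilde{\mathsf q}_1=\mu^{2-2m}\varepsilon^{2d_1}w_1\mathcal R^{2d_1}f+O_1(a_1\eta^{1/2}/g),$$
where now
$$a_1=\mu^{2-2m}(\varepsilon/g)^{2d_1},\qquad w_1=\prod_{i<d_1}W''_{i,i+1}(s_{i,0}),\qquad f=-\mu^{2m-2}\mathsf W'_{d_1,d_1+1}(x_{d_1}-x_{d_1+1}).$$

Since $x_{d_1}=O(r^{1/k})=O(g^4)$, we have $f=c\,x_{d_1+1}^{2m-1}+O(g^4)$. By (2) and $(2m-1)/(k-1)<2$, some fixed nonzero Fourier mode of $f$ has modulus at least $cg^2$. Hence
$$\overline{v_1^2}\ge a_1^2\big(cg^{4n}w_1^2-Cg^{5n}\mathfrak m_1^2\big).\tag{10}$$

Define $O_n,a_n,w_n,\mathfrak m_n$ in the same way at the other end of the chain. In this section put
$$a=a_1\mathfrak m_1+a_n\mathfrak m_n,\qquad O_*(\beta)=O_1(\beta a_1)+O_n(\beta a_n).$$
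A function in $O_*(\beta)$ is bounded pointwise by $C\beta a$. It is also $O(r\beta)$, because $a_1M=O((\mu^2/g^2)^{d_1})$, and similarly at the other end.

**Averaging.** We have
$$\tilde{\mathsf q}_b,\,v_b=O_*(1),\qquad\tilde{\mathsf p}_b-v_b=O_*(\eta^{1/2}),\qquad\mathsf p_b=O(r).$$
Define $F$, $G_1$ and $G$ as in Lemma 8. Then $F=O_*(r)$. By rule 3, $\varepsilon\mathcal B_0$ gains a factor $\eta$ in the weighted classes. Thus $G_1=O_*(\varepsilon r/g)$ and $\{\mathsf q_b,G_1\}=O_*(\eta)$.

The function $(\mathcal B-\mathcal B_0)G_1$ is the sum over $b$ of
$$\frac{\gamma_bT_b}E\Big(\{\tilde{\mathsf q}_b,\{\mathsf q_b,G_1\}\}+\{\bar{\mathsf q}_b,\{\tilde{\mathsf q}_b,G_1\}\}\Big)-\gamma_b\tilde{\mathsf p}_b\{\mathsf q_b,G_1\}+\Big(\frac{\tau_b}{\sqrt E}-\gamma_b\bar{\mathsf p}_b\Big)\{\tilde{\mathsf q}_b,G_1\}.$$
By (5) and rule 3, these three terms are bounded by $Ca^2\varepsilon r/g$ times, respectively,
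$$E^{-1}\mu^{-3}r^{-3},\qquad\mu^{-1}r^{-3/2},\qquad\mu^{-2}r^{-1/2}.$$
Each is therefore at most $C\eta^{1/2}a^2$. The same bound holds for $E^{-1}\{\tilde{\mathsf q}_b,v_b\}$, for $(\tilde{\mathsf p}_b-v_b)v_b$ and for $\Gamma(G)-\Gamma(J)$. Since $a$ is invariant, (8) holds pointwise with error $C\eta^{1/2}a^2$. With (10), this gives
$$LG+\theta\Gamma(G)\le-c_3g^{4n}\sum_ba_b^2w_b^2+Cg^{5n}a^2.\tag{11}$$

**A final corrector.** Define the polynomial in $t$
$$w_1(t)=\prod_{i<d_1}W''_{i,i+1}\Big(\sum_{l\le l_0}s_{i,l}\,t^l/l!\Big).$$
It satisfies $w_1(0)=w_1$ and $\eta^{-1/2}\mathcal Aw_1(t)\equiv\partial_tw_1(t)$.

For polynomials of bounded degree on $[0,1]$, compactness gives $\|\prod_if_i\|_{L^2}\ge c\prod_i\|f_i\|_\infty$. Since $W''(s)\ge c(1+|s|)^{2m-2}$, we conclude that $\int_0^1w_1(t)^2dt\ge c\,\mathfrak m_1^2$.

Set $u_1=-\varepsilon\eta^{-1/2}\int_0^1(1-t)w_1(t)^2dt$. By rule 3, the functions $u_1$, $\{\mathsf q_b,u_1\}$ and $\mathcal Bu_1$ are all bounded by $Cr^8\mathfrak m_1^2$. Integration by parts in $t$ therefore gives
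$$Lu_1\le w_1^2-c\,\mathfrak m_1^2.$$

Define $u_n$ likewise, and put $G'=G+c_3g^{4n}\sum_ba_b^2u_b$. This changes both $G$ and $\Gamma(G)$ by at most $Cr^8a^2$. By (11),
$$LG'+\theta\Gamma(G')\le-cg^{4n}a^2\le-cg^{4n}\mu^{-4}\varepsilon^{4D}\le-c\,\varepsilon^{4D}.$$
So $\Psi=\theta E\,G'\circ\Phi^{-1}$ has the required properties. This completes the proof of Proposition 7. ∎

## 7. Proof of Theorem 2

Put $g_j=K^{-(8A+n)^j}$ and $r_j=g_j^{2A}$. Take $\delta$ so small that $\mu\le r_n^{10}$.

**Lemma 10.** *For every $\nu\in\mathbb R^n$ there are $j\in\{0,\dots,n\}$ and a vector $\omega$ satisfying (3) with $g=g_j$, such that $|\nu-\omega|\le r_j^4$.*

*Proof.* The subspaces
$$\Lambda_j=\operatorname{span}\{\ell\in\mathbb Z^n:|\ell|\le K,\ |\ell\cdot\nu|\le2g_j\},\qquad 0\le j\le n+1,$$
decrease with $j$. So $\Lambda_j=\Lambda_{j+1}$ for some $j\le n$. Let $\omega$ be the orthogonal projection of $\nu$ onto $\Lambda_j^\perp$.

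Choose a basis of $\Lambda_j$ among the vectors that define $\Lambda_{j+1}$. Its Gram matrix has determinant at least $1$ and eigenvalues at most $nK^2$. Its least eigenvalue is therefore at least $(nK^2)^{1-n}$. Hence
$$|\nu-\omega|\le CK^{n-1}g_{j+1}\le g_j^{8A}=r_j^4.$$
Now let $|\ell|\le K$. If $\ell\in\Lambda_j$, then $\ell\cdot\omega=0$. Otherwise $|\ell\cdot\omega|\ge2g_j-Kr_j^4\ge g_j$. ∎

If all $\nu_i\ge0$, then all $\omega_i\ge0$, since a nonzero $|\omega_i|$ is at least $g_j$. So $\omega$ is a possible frequency vector for oscillators too.

For each large dyadic $E$ and each $j\le n$, choose a maximal $r_j^4$-separated set of vectors $\omega$ for which $(E,g_j,\omega)$ is a chart. This gives at most $E^C$ charts at scale $E$. In each chart, take a smooth cutoff $0\le\zeta\le1$ with $\zeta=O(1)$, equal to $1$ on $\Omega_{1/2}$ and compactly supported in $\Omega_1$. Define
$$V=1+\sum_{\text{charts}}\zeta\,\exp\big(\Psi+\theta Er^3\big).$$
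At a point of large energy $H$, at most $H^C$ terms are nonzero, and each has $E\asymp H$. By Proposition 7,
$$\Big|\Psi+\theta Er^3-\theta\big(H+Er^3-E(h-J)\big)\Big|\le CEr^4.\tag{12}$$

**Upper bound.** Since $h\ge J$ and $r^3\le E^{-3\delta}$, (12) gives $V\le e^{\theta H+H^{1-\delta}}$ for large $H$.

**Lower bound.** Given a point of large energy, choose a dyadic $E$ with $1\le H/E<2$, and apply Lemma 10 to its frequency vector $\nu$. One of the chosen charts then has $|\nu-\omega|\le2r^4$. By (4), $h-J\le Cr^4$ in this chart, so the point lies in its $\Omega_{1/2}$. By (12), this single term gives $V\ge e^{\theta H}$.

**Drift.** In each chart,
$$L(\zeta e^\Psi)=\zeta Le^\Psi+e^\Psi\Big(L\zeta+2\sum_b\gamma_bT_b\,\partial_{p_b}\zeta\,\partial_{p_b}\Psi\Big).$$
The expression in parentheses is bounded by $E^C$ and vanishes on $\Omega_{1/2}$. Outside $\Omega_{1/2}$, (4) and (12) give
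$$\Psi+\theta Er^3\le\theta H-cEr^2\le\theta H-c\sqrt H.$$
Summing over charts and using $e^{\theta H}\le V$, we obtain for large $H$
$$LV\le-cH^{1-1/\kappa}(V-1)+H^Ce^{-c\sqrt H}\,V\le-c'H^{1-1/\kappa}V.\qquad∎$$

## 8. Proof of Theorem 1

### 8.1 Minorization

This step is standard. Let $X_0$ be the drift vector field. The bracket $[\partial_{p_j},X_0]$ equals $\partial_{q_j}$ modulo $\partial_{p_j}$.

If $j$ is the parent of $i$, then $\operatorname{ad}_{\partial_{q_j}}^lX_0$ equals $\pm W_{ij}^{(l+1)}\partial_{p_i}$, modulo momentum directions at sites less deep than $i$. At each point this coefficient is nonzero for some $l\ge1$. By induction on depth, the parabolic Hörmander condition holds. The same argument applies to a path with a bath at one end only.

By Hörmander's theorem [16], $P_t$ has a jointly smooth density, and every invariant probability measure has a smooth density.

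The Hamiltonian flow preserves volume and the compact sublevel sets of $H$, so it is recurrent. A control-affine system with recurrent drift and full Lie rank is controllable [17, Chapter 4]. The friction and the forces $\tau_b$ can be absorbed into the controls. Hence every point can be steered to a minimum $X_*$ of $H$ and held there. By the support theorem [18], $P_t(X,O)>0$ for every $X$, every open $O\ni X_*$ and all large $t$.

Choose balls $O\ni X_*$ and $O'$ such that the density of $P_1$ is bounded below on $O\times O'$. The function $P_t(\cdot,O)$ is lower semicontinuous, so $\int_{O'}P_t(X,O)\,dX>0$ for all large $t$. It follows that $\inf_OP_t(\cdot,O)>0$ for all large $t$.

Any compact set is covered by finitely many open sets, on each of which some $P_s(\cdot,O)$ is bounded below. Thus, for all large $t$,
$$P_t(X,\cdot)\ge c_t\,\mathrm{Leb}|_{O'},\qquad c_t>0,$$
uniformly on that compact set. In other words, compact sets are small.

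### 8.2 Parts (a) and (b)

We use the theorem of Douc, Fort and Guillin [19], in the form given in [20, Theorem 4.1]:

*Suppose that $V\ge1$ has compact, small sublevel sets and that $LV\le C-\varphi(V)$, where $\varphi$ is strictly concave and increases from $\varphi(0)=0$ to infinity. Then there is a unique invariant probability measure $\pi$, the function $\varphi(V)$ is $\pi$-integrable, and*
$$\|P_t(X,\cdot)-\pi\|_{TV}\le\frac{CV(X)}{\psi(t)}+\frac C{\varphi(\psi(t))},\qquad\text{where }\psi'=\varphi(\psi),\ \psi(0)=1.$$

In Theorem 2, $\log V\asymp H$ at infinity. If $\kappa<1$, we may therefore take $\varphi(s)=cs(\log s)^{1-1/\kappa}$ for large $s$, which gives $\log\psi(t)\asymp t^\kappa$. If $\kappa=1$, then $LV\le C-cV$, and Harris' theorem [20] gives the same conclusions with an exponential rate.

Applying Theorem 2 with a slightly larger $\theta$ proves (a). Applying it with a slightly smaller $\theta$ proves (b).

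### 8.3 Part (c)

Keep $V$ and $\delta$ from Theorem 2. We use a single chart, built with a much smaller parameter $\delta_*<\delta/(4A)$ in place of $\delta$.

Take $g=E^{-\delta_*}$. Let $\omega$ be supported on one site of depth $D$, with $h(I^\omega)=1$. This is a chart for every large $E$, and it has $d=D$. Moreover $Er^2=E^{1-4A\delta_*}\gg E^{1-\delta}$.

Start the process at a point $X$ with $I=I^\omega$. Let $\sigma$ be its exit time from $\Omega_{1/2}$, and put
$$t_E=r^3a^{-2}=E^{1/\kappa-(6A+4D)\delta_*}.$$
Let $G$ be the function of Lemma 8 with $\theta=0$, written in the original variables. Then $|LG|\le Ca^2$ and $|\partial_{p_b}G|\le Ca/\sqrt E$. Itô's formula gives
$$\mathbb E\,|G(X_{\sigma\wedge t_E})-G(X)|\le Cr^3+C(r^3/E)^{1/2}\le Cr^3.$$

We have $H/E=G+(h-J)+O(r^8)$. The term $h-J$ vanishes at $X$ and is at least $c_1r^2$ at $X_\sigma$. So on the event $\{\sigma\le t_E\}$, either
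$$|G(X_\sigma)-G(X)|\ge\tfrac13c_1r^2\qquad\text{or}\qquad H(X_\sigma)\ge H(X)+\tfrac13c_1Er^2.$$
The first alternative has probability at most $Cr$. For the second, use $\mathbb EV(X_{\sigma\wedge t_E})\le V(X)+Ct_E$. By the two-sided bound on $V$, its probability is at most $\exp(CE^{1-\delta}-cEr^2)$. Hence $\mathbb P(\sigma\le t_E)\to0$ as $E\to\infty$.

On $\Omega_{1/2}$ we have $H\ge E/2$, whereas $\pi(H\ge E/2)\to0$. Therefore
$$\Delta(t_E)\ge\tfrac12e^{-2\theta E}$$
for all large $E$. Since $\delta_*$ can be taken arbitrarily small, (c) follows. ∎

## References

1. S. Elesaely, D. P. Herzog, K. L. Liss, *Quantitative positivity of transition densities for random perturbations of Hamiltonian systems*, arXiv preprint (2025).
2. J.-P. Eckmann, C.-A. Pillet, L. Rey-Bellet, *Non-equilibrium statistical mechanics of anharmonic chains coupled to two heat baths at different temperatures*, Comm. Math. Phys. 201 (1999).
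3. J.-P. Eckmann, M. Hairer, *Non-equilibrium statistical mechanics of strongly anharmonic chains of oscillators*, Comm. Math. Phys. 212 (2000).
4. L. Rey-Bellet, L. E. Thomas, *Exponential convergence to non-equilibrium stationary states in classical statistical mechanics*, Comm. Math. Phys. 225 (2002).
5. P. Carmona, *Existence and uniqueness of an invariant measure for a chain of oscillators in contact with two heat baths*, Stochastic Process. Appl. 117 (2007).
6. N. Cuneo, J.-P. Eckmann, M. Hairer, L. Rey-Bellet, *Non-equilibrium steady states for networks of oscillators*, Electron. J. Probab. 23 (2018).
7. M. Hairer, J. C. Mattingly, *Slow energy dissipation in anharmonic oscillator chains*, Comm. Pure Appl. Math. 62 (2009).
8. N. Cuneo, J.-P. Eckmann, C. Poquet, *Non-equilibrium steady state and subgeometric ergodicity for a chain of three coupled rotors*, Nonlinearity 28 (2015).
9. N. Cuneo, J.-P. Eckmann, *Non-equilibrium steady states for chains of four rotors*, Comm. Math. Phys. 345 (2016).
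10. N. Cuneo, C. Poquet, *On the relaxation rate of short chains of rotors interacting with Langevin thermostats*, arXiv:1604.03408.
11. N. Cuneo, J.-P. Eckmann, C. E. Wayne, *Energy dissipation in Hamiltonian chains of rotators*, arXiv:1702.06464.
12. A. Dymov, L. Lokutsievskiy, A. Sarychev, *Strict Lyapunov functions and energy decay in Hamiltonian chains with degenerate damping*, arXiv:2406.19499.
13. J. Lu, *Log-Sobolev inequalities for boundary-driven anharmonic chains*, arXiv:2607.13953.
14. N. N. Nekhoroshev, *An exponential estimate of the time of stability of nearly integrable Hamiltonian systems*, Russian Math. Surveys 32 (1977).
15. P. Lochak, *Canonical perturbation theory via simultaneous approximation*, Russian Math. Surveys 47 (1992).
16. L. Hörmander, *Hypoelliptic second order differential equations*, Acta Math. 119 (1967).
17. V. Jurdjevic, *Geometric Control Theory*, Cambridge University Press (1997).
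18. D. W. Stroock, S. R. S. Varadhan, *On the support of diffusion processes with applications to the strong maximum principle*, Proc. Sixth Berkeley Symposium, vol. III (1972).
19. R. Douc, G. Fort, A. Guillin, *Subgeometric rates of convergence of f-ergodic strong Markov processes*, Stochastic Process. Appl. 119 (2009).
20. M. Hairer, *Convergence of Markov processes*, lecture notes.
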